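\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\osc}{osc}

\title[Gradient regularity without ellipticity]{Local and global gradient regularity for planar variational equations with bounded sources and no ellipticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study $-\diver DF(Du)=f$ in the plane, with $F$ convex, $f$ bounded, and no hypothesis on $D^2F$. Lipschitz solutions are $C^1$ if $F$ is strictly convex, and have a continuous stress field if $F$ is differentiable. For every superlinear $F$, solutions of the Dirichlet problem under the bounded slope condition are globally Lipschitz. These results rest on a sharp pointwise bound for the stress that contains no ellipticity constant. Gradient continuity fails if $f$ only belongs to $L^d$ for all finite $d$.
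\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the gradient of solutions to
\begin{equation}\label{eq}
-\diver DF(Du)=f\quad\text{in }\Omega,
\end{equation}
the Euler--Lagrange equation of
\[
\mathcal F(u;\Omega)=\int_\Omega\big(F(Du)-fu\big)\,dx .
\]
The data are
\begin{itemize}
\item an open set $\Omega\subset\R^2$;
\item a bounded measurable function $f$;
\item a convex function $F:\R^2\to\R$.
\end{itemize}

For operators of $p$-Laplace and Orlicz--Laplace type, $Du$ is H\"older continuous once $f\in L^d$ with $d$ larger than the dimension. Local and global estimates are given by Antonini \cite{A}. That theory needs all eigenvalues of $D^2F(\xi)$ to be comparable to one function of $|\xi|$. We ask what survives in the plane when nothing is assumed on $D^2F$.

Since $F$ need not be differentiable, we fix the terminology. A locally Lipschitz function $u$ is a \emph{solution} of \eqref{eq}, with \emph{stress} $\sigma$, if $\sigma\in\partial F(Du)$ a.e.\ and $-\diver\sigma=f$ in distributions. It is a \emph{local minimizer} if $\mathcal F(u;\Omega')\le\mathcal F(u+\varphi;\Omega')$ for all $\Omega'\Subset\Omega$ and all Lipschitz $\varphi$ with compact support in $\Omega'$. Every solution is a local minimizer.

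Our first theorem is local.

\begin{theorem}[Local regularity]\label{thm:loc}
Let $F:\R^2\to\R$ be convex, let $f\in L^\infty_{loc}(\Omega)$, and let $u$ be a locally Lipschitz local minimizer of $\mathcal F$.
\begin{enumerate}
\item[(i)] If $F$ is strictly convex, then $u\in C^1(\Omega)$.
\item[(ii)] If $F\in C^1(\R^2)$, then the stress $DF(Du)$ is continuous in $\Omega$.
\end{enumerate}
If $\Omega=B_1$, the modulus of continuity in $B_{1/2}$ depends only on $F$ and on upper bounds for $\|Du\|_{L^\infty(B_1)}$ and $\|f\|_{L^\infty(B_1)}$.
\end{theorem}

We turn to the Dirichlet problem. A function $g:\partial\Omega\to\R$ satisfies the \emph{bounded slope condition} with constant $K$ if for each $y\in\partial\Omega$ there are affine functions $a_y^\pm$, with slopes of norm at most $K$, such that $a_y^-\le g\le a_y^+$ on $\partial\Omega$ and $a_y^\pm(y)=g(y)$. Affine data have this property, and so do $C^2$ data on uniformly convex domains. We call $F$ \emph{superlinear} if $F(\xi)/|\xi|\to\infty$ as $|\xi|\to\infty$.

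\begin{theorem}[Global Lipschitz regularity, Dirichlet problems]\label{thm:dir}
Let $F:\R^2\to\R$ be convex and superlinear. Let $\Omega\subset\R^2$ be bounded, open and convex, let $f\in L^\infty(\Omega)$, and let $g$ satisfy the bounded slope condition with constant $K$. Then $\mathcal F(\cdot\,;\Omega)$ attains its minimum among the functions of $W^{1,1}(\Omega)$ with trace $g$. Every minimizer $u$ is a Lipschitz solution of \eqref{eq}, and
\[
\|Du\|_{L^\infty(\Omega)}\le C\big(F,\,K,\,\|f\|_{L^\infty(\Omega)}\diam\Omega\big).
\]
\end{theorem}

Together, the two theorems give a statement with no a priori assumption on $u$.

\begin{corollary}
In the setting of Theorem \ref{thm:dir}, if $F$ is strictly convex, then the minimizer is unique and belongs to $C^{0,1}(\overline\Omega)\cap C^1(\Omega)$.
\end{corollary}

Both theorems come from the following estimate. We call $F$ \emph{regular} if it is smooth and $\lambda I\le D^2F\le\Lambda I$ for some $0<\lambda\le\Lambda$. These two constants do not enter the estimate. We write $F^*$ for the Legendre transform of $F$.

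\begin{theorem}[Universal bound for the stress]\label{thm:univ}
Let $F$ be regular. Let $u\in C^\infty(\R^2)$ have $\ell\Z^2$-periodic gradient, and put $f=-\diver DF(Du)$. Let $c>0$ satisfy $c\ge\frac12\|f\|_\infty$. Then every value $\sigma$ of $DF(Du)$ satisfies
\begin{equation}\label{univ}
F^*(\sigma)-F^*(\sigma-cz)\le c\,\max_{x\in\R^2}\big(u(x+z)-u(x)\big)\qquad\text{for all }z\in\R^2 .
\end{equation}
In particular, if $u$ is periodic and $\min F=0$, then
\begin{equation}\label{univ2}
F^*\big(DF(Du)\big)\le\tfrac12\,\|f\|_\infty\osc_{\R^2} u .
\end{equation}
\end{theorem}

The constant $\frac12$ is best possible. To see this, take $F=|\xi|^2/2$ and let $f$ approximate a square wave in $x_1$.

Our last theorem shows that the assumption on $f$ is optimal in the Lebesgue scale. Without ellipticity, the threshold $d>2$ of \cite{A} becomes $d=\infty$.

\begin{theorem}[Optimality]\label{thm:ex}
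There are a strictly convex superlinear $F$ and a function $f\in\bigcap_{d<\infty}L^d(B_1)$ for which \eqref{eq} has a Lipschitz solution that is not $C^1$.
\end{theorem}

\subsection*{Examples of admissible integrands}
Theorem \ref{thm:loc}(i) applies to $|\xi_1|^{p}+|\xi_2|^{q}$ and $|\xi|+|\xi|^p$ for all $p,q>1$. It also applies to $\psi(\xi_1)+\psi(\xi_2)$ with $\psi'$ strictly increasing and singular, for which $D^2F=0$ almost everywhere. Part (ii) covers $\operatorname{dist}(\xi,E)^p$ for any convex set $E$ and $p>1$. Theorem \ref{thm:dir} allows all of these when they are superlinear, as well as arbitrarily fast or unbalanced growth.

As $f$ is merely bounded, it may depend on $u$ and $Du$. For instance, Theorem \ref{thm:loc} applies to almost every time slice of a Lipschitz solution of $u_t=\diver DF(Du)$.

\subsection*{Overview of the literature}
For the uniformly elliptic Orlicz theory we refer to \cite{Li,A}. De Silva and Savin \cite{DSS} asked whether Lipschitz minimizers of $\int F(Du)$ are $C^1$ for every strictly convex $F$. They proved this in the plane under conditions on the sets where $D^2F$ degenerates or blows up. Lacombe and Lamy \cite{LL} only require the intersection of these two sets to be finite. Lacombe \cite{La} describes blow-up limits in terms of that intersection. Lamy and Tione \cite{LT} allow it to lie on suitable curves, and show in general that the non-differentiability set is $\mathcal H^1$-null. These results concern $f=0$, where Theorem \ref{thm:loc}(i) reduces to the planar case of the question in \cite{DSS}. The analogous statement is false in dimension four \cite{Mo}, and it is false in the plane for strictly monotone fields that are not gradients \cite{LL}.

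With a source term, continuity results for very degenerate equations are due to Santambrogio and Vespri \cite{SV}, Colombo and Figalli \cite{CF}, and Lledos \cite{Ll}. They assume ellipticity outside a degeneracy set of restricted shape.

For $f=0$, global Lipschitz bounds under the bounded slope condition belong to the Hilbert--Haar theory \cite{St}. For $f\in L^\infty$, Bousquet and Brasco \cite{BB} obtain them in every dimension, under a uniform convexity condition at infinity. For Orlicz operators and their anisotropic versions, see \cite{CM,AC}. In the plane, Theorem \ref{thm:dir} removes every assumption of this kind.

\subsection*{Main novelties and ideas of the proofs}
When $f\ne0$, the derivatives of $u$ no longer obey the maximum principle. The perturbation method of \cite{A} is also unavailable, since the homogeneous equation has no power decay estimate to perturb. The danger is that the slope of $u$ drifts slowly across infinitely many scales. This is exactly what happens in Theorem \ref{thm:ex}.

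Theorem \ref{thm:univ} excludes such a drift. Its proof doubles the variables, as in \cite{IL,ACl}, and uses $F^*$ as a comparison function, as in \cite{Ce}. However, we do not look at a maximum point. We show that at \emph{every} critical point of the two-point function the Hessian is positive on a $2$-plane. Loops in its superlevel sets can then be pushed to infinity, in the spirit of \cite{AF}, and a winding number gives \eqref{univ}.

The estimate provides a family of solutions of \eqref{eq} which have a prescribed gradient at a point and are almost affine at small scales. They replace the tangent planes of the homogeneous theory. In particular, the difference between $u$ and such a solution has at least four nodal domains. For tangent planes this fact is used in \cite{DSS}, and the topology of the associated quasiregular maps is used in \cite{LT}. An index count then gives Theorem \ref{thm:dir}.

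For Theorem \ref{thm:loc} we blow up at a point of discontinuity and glue the limit to a comparison solution. This produces a Lipschitz solution in a half-plane whose boundary values have a corner. We rule this out by comparison with the support functions of the sections of $F$.

Our arguments are two-dimensional, and we do not know whether Theorems \ref{thm:dir} and \ref{thm:univ} hold in higher dimensions. We do not treat Neumann conditions or the continuity of $Du$ at the boundary.

\subsection*{Plan of the paper}
Section \ref{s:pre} contains preliminary facts. Section \ref{s:per} proves Theorem \ref{thm:univ} and builds the comparison solutions. Section \ref{s:dir} proves Theorem \ref{thm:dir}. Section \ref{s:half} studies the homogeneous problem in a half-plane. Theorems \ref{thm:loc} and \ref{thm:ex} are proved in Sections \ref{s:loc} and \ref{s:ex}.

\subsection*{Notation}
We write $B_r$ for the open disc of radius $r$ centered at $0$, and $J(a,b)=(-b,a)$. We set $\HH=\{x_1>0\}$ and $w_+=\max\{w,0\}$. We identify $\R^2$ with $\C$ when convenient. Mollifiers are even and nonnegative. For integrands, $F_k\to F$ means locally uniform convergence.

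\section{Preliminary results}\label{s:pre}

\subsection{Convex integrands}
A convex superlinear $F$ is a limit of regular integrands: mollify $\inf_\zeta\big(F(\zeta)+k|\xi-\zeta|\big)$ at scale $1/k$ and add $|\xi|^2/k$.

If $F$ is regular and $f$ is smooth, $W^{1,2}$ solutions of \eqref{eq} are smooth and satisfy local $C^{1,\beta}$ estimates. They are $C^1$ up to the boundary if the domain and the Dirichlet data are smooth. See \cite[Theorem 1.1, Corollary 1.4]{A} and \cite{GT}. The constants in these results depend on $\lambda,\Lambda$, and we only use them qualitatively.

\begin{lemma}\label{l:conj}
Let $F$ be convex and superlinear, and let $F_k\to F$ be regular. Then $F_k^*\to F^*$ locally uniformly. Hence $DF_k$ and $DF_k^*$ are bounded on bounded sets, uniformly in $k$.
\end{lemma}

\begin{proof}
Given $R$, choose $\rho$ with $F(\xi)-R|\xi|>F(0)+1$ for $|\xi|=\rho$. By convexity, for $|\tau|\le R$ and large $k$, the suprema defining $F^*(\tau)$ and $F_k^*(\tau)$ are attained in $B_\rho$. This gives the convergence. Locally uniformly bounded convex functions are locally uniformly Lipschitz, which gives the last assertion.
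\end{proof}

\subsection{Limits of solutions}

\begin{lemma}\label{l:lim}
Let $F_k\to F$ be convex, and let $u_k$ be solutions for $F_k,f_k$ with stresses $\sigma_k$. Suppose that $Du_k$ and $f_k$ are uniformly bounded, that $u_k\to u$ locally uniformly, and that $\sigma_k\to\sigma$ and $f_k\to f$ weakly$^*$. Then $u$ is a solution for $F,f$ with stress $\sigma$.
\end{lemma}

\begin{proof}
Clearly $-\diver\sigma=f$. For $0\le\chi\in C_c^\infty$ we have
\[
\int\chi\,\sigma_k\cdot Du_k=\int u_k(f_k\chi-\sigma_k\cdot D\chi)\to\int\chi\,\sigma\cdot Du .
\]
By lower semicontinuity, the inequality $\int\chi\,[F_k(\xi)-F_k(Du_k)-\sigma_k\cdot(\xi-Du_k)]\ge0$ passes to the limit for every $\xi\in\R^2$. Thus $\sigma\in\partial F(Du)$ a.e.
\end{proof}

A \emph{homogeneous pair} for $F$ is a pair $(u,v)$ of Lipschitz functions with
\begin{equation}\label{pair}
-JDv\in\partial F(Du)\quad\text{a.e.}
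\end{equation}
Then $u$ solves \eqref{eq} with $f=0$. If $F$ is superlinear, $v$ solves the same equation for the finite integrand $\zeta\mapsto F^*(-J\zeta)$, with stress $JDu$. This integrand is strictly convex when $F\in C^1$; see \cite[Theorem 26.3]{R}.

\subsection{Differences of solutions in the plane}

\begin{lemma}\label{l:plane}
Let $F$ be regular, and let $u,U$ be smooth solutions of \eqref{eq} with the same $f$ in a convex domain $D$. Suppose that $w=U-u$ is not constant, and define $w^*$ by $Dw^*=J\big(DF(DU)-DF(Du)\big)$.
\begin{enumerate}
\item[(a)] The zeros of $Dw$ are isolated and have negative index.
\item[(b)] Let $Dw(x_0)=0$ and $w(x_0)=w^*(x_0)=0$, and let $B\Subset D$ be a disc containing $x_0$. Then there are two paths from $x_0$ to $\partial B$ on which $w^*=0$ and which, apart from $x_0$, lie in different components of $\overline B\cap\{w>0\}$.
\end{enumerate}
Statement (b) also holds with $w$ and $w^*$ exchanged.
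\end{lemma}

\begin{proof}
We have $\diver(A\,Dw)=0$ and $Dw^*=JA\,Dw$, where $A=\int_0^1D^2F(Du+tDw)\,dt$ is smooth, symmetric and positive. By \cite{HW}, $w-w(y)$ vanishes to a finite order $\nu\ge1$ at each point $y$. Its leading Taylor polynomial solves the equation with coefficients frozen at $y$. So, in suitable linear coordinates $z$ centered at $y$, and after multiplying $w^*$ by a positive constant,
\[
w+iw^*=\text{const}+\alpha z^\nu+O(|z|^{\nu+1}),\qquad\alpha\ne0 ,
\]
and this expansion may be differentiated. The critical points are those with $\nu\ge2$, and their index is $1-\nu$. This proves (a). It also shows that neither $w$ nor $w^*$ has a local extremum.

Near $y$, the level set of $w^*$ through $y$ consists of $2\nu$ arcs issuing from $y$. Since $\det(Dw,Dw^*)=A\,Dw\cdot Dw$, the function $w$ is strictly monotone on them, alternately increasing and decreasing. Thus two increasing arcs leave $x_0$, and each can be prolonged in $\{w^*=0\}$, with $w$ increasing, until it reaches $\partial B$.

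If the two paths lay in the same component of $\overline B\cap\{w>0\}$, some Jordan curve in $\{w>0\}\cup\{x_0\}$ would enclose a decreasing arc. Then $w$ would have an interior minimum, which is impossible. The argument is symmetric in $w$ and $w^*$.
\end{proof}

\section{The periodic problem}\label{s:per}

\subsection{Two lemmas}
The first lemma is where the dimension enters.

\begin{lemma}\label{l:alg}
Let $c>0$, and let $P,N$ be symmetric $2\times2$ matrices with $\tr P>-2c$ and $\tr N>-2c$. Then
\[
Q(X,Y)=PY\cdot Y+NX\cdot X+c\,|Y-X|^2
\]
is positive definite on some $2$-dimensional subspace of $\R^2\times\R^2$.
\end{lemma}

\begin{proof}
In complex notation,
\[
PY\cdot Y=\tfrac12(\tr P)|Y|^2+\operatorname{Re}(\alpha Y^2),\qquad NX\cdot X=\tfrac12(\tr N)|X|^2+\operatorname{Re}(\beta X^2)
\]
for some $\alpha,\beta\in\C$. Choose $(a,b)\in\C^2\setminus\{0\}$ with $\alpha a^2+\beta b^2=0$. Replacing $b$ by $-b$ if necessary, we have $|a-b|^2\ge|a|^2+|b|^2$. Then, for $\tau\in\C\setminus\{0\}$,
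\[
Q(b\tau,a\tau)\ge\Big[\big(c+\tfrac12\tr P\big)|a|^2+\big(c+\tfrac12\tr N\big)|b|^2\Big]|\tau|^2>0 .\qedhere
\]
\end{proof}

\begin{lemma}\label{l:top}
Let $\Psi$ be a smooth function with compact sublevel sets on a manifold without boundary. Suppose that at each critical point the Hessian of $\Psi$ is positive definite on some $2$-plane. Let $\Theta:\{\Psi>0\}\to\C\setminus\{0\}$ be continuous, and suppose that it has a continuous argument on $\{\Psi>t\}$ for some $t>0$. Then $\Theta$ has winding number zero along every loop in $\{\Psi>0\}$.
\end{lemma}

\begin{proof}
We first show that each point $p$ has arbitrarily small contractible neighborhoods $V$ such that $V\cap\{\Psi>\Psi(p)\}$ is connected and has $p$ in its closure. At a regular point this follows from the implicit function theorem.

At a critical point, take coordinates $(s,r)$ centered at $p$, with $s\in\R^2$ ranging over the given $2$-plane. For small $\rho$, the function $\Psi$ is strictly convex in $s$ on $\{|s|\le\rho,\ |r|\le\rho\}$. Hence $\Psi(s,0)>\Psi(p)$ for $0<|s|\le\rho$. Choose $\rho'\le\rho$ such that $\Psi>\Psi(p)$ on the connected set $T=\{|s|=\rho,\ |r|\le\rho'\}$, and let $V=\{|s|\le\rho,\ |r|\le\rho'\}$. By convexity, each point of $V$ is joined to $T$ by a segment along which $\Psi$ does not decrease. So $V$ has the required properties.

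Suppose now that the conclusion fails. Let $t_*$ be the supremum of $\min_\gamma\Psi$ over the loops $\gamma$ in $\{\Psi>0\}$ along which $\Theta$ has nonzero winding number. By hypothesis $0<t_*<\infty$. On the open set $\{\Psi>t_*\}$ all winding numbers vanish, so $\Theta$ has a continuous argument $\theta$ there.

If $\Psi(p)=t_*$, take $V\subset\{\Psi>0\}$ as above. On the connected set $V\cap\{\Psi>t_*\}$, $\theta$ agrees with a continuous argument of $\Theta$ defined on all of $V$. Hence $\theta$ extends to a continuous argument on $\{\Psi\ge t_*\}$.

By Tietze's theorem, extend $\theta$ to a continuous real function on the whole manifold. Then $\operatorname{Re}(\Theta e^{-i\theta})>0$ on $\{\Psi\ge t_*\}$. By compactness the same holds on $\{\Psi>t_*-\e\}$ for some $\e>0$. So $\Theta$ has a continuous argument on this set, contrary to the definition of $t_*$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:univ}}
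By continuity we may assume $c>\frac12\|f\|_\infty$. Let $\sigma=DF(Du(x_0))$ and
\[
\Psi(x,z)=u(x+z)-u(x)+\frac1c\big(F^*(\sigma-cz)-F^*(\sigma)\big).
\]
This is a smooth function on $(\R^2/\ell\Z^2)\times\R^2$. Its sublevel sets are compact, because $F^*$ grows quadratically.

Let $(x,z)$ be a critical point and $y=x+z$. Then $Du(x)=Du(y)=DF^*(\sigma-cz)$. Let $A$ be the value of $D^2F$ at this vector, so that $D^2F^*(\sigma-cz)=A^{-1}$. In the variables $(x,y)$, the Hessian of $\Psi$ evaluated at $(A^{1/2}X,A^{1/2}Y)$ is the form $Q$ of Lemma \ref{l:alg}, with
\[
P=A^{1/2}D^2u(y)A^{1/2},\qquad N=-A^{1/2}D^2u(x)A^{1/2}.
\]
The equation gives $\tr P=-f(y)$ and $\tr N=f(x)$. So the Hessian is positive definite on a $2$-plane.

The point $(x_0,0)$ is itself critical, and $\Psi$ vanishes on $\{z=0\}$. The corresponding $2$-plane therefore projects isomorphically onto the $z$-plane. Small circles in it, centered at $(x_0,0)$, lie in $\{\Psi>0\}$, and their projections wind once around $z=0$.

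Suppose that \eqref{univ} fails at some $z_0$. Then $z_0\ne0$ and $\Psi(\cdot,z_0)<0$. Hence
\[
\Theta(x,z)=\frac{z}{z-z_0}
\]
is continuous and nonzero on $\{\Psi>0\}$. For large $t$ we have $|z|>|z_0|$, and so $\operatorname{Re}\Theta>0$, on $\{\Psi>t\}$. But $\Theta$ has winding number $\pm1$ along the small circles above. This contradicts Lemma \ref{l:top} and proves \eqref{univ}.

Taking $z=\sigma/c$ and using $F^*(0)=-\min F$ gives \eqref{univ2}. \qed

\subsection{Comparison solutions}

\begin{proposition}\label{p:comp}
Let $F$ be regular, let $f\in C^\infty(B_{2R})$, and let $\e>0$ satisfy $\e\ge4R\|f\|_\infty$. For every $x_0\in B_R$ and $\xi_0\in\R^2$ there are $U\in C^\infty(\R^2)$ and $\bar\xi\in\R^2$ with the following properties. The function $U$ solves \eqref{eq} in $B_R$, and $DU(x_0)=\xi_0$. Moreover, with $G(\tau)=F^*(\tau)-\bar\xi\cdot\tau$, every value $\Sigma$ of $DF(DU)$ satisfies
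\begin{equation}\label{comp}
|\bar\xi|\le2\max_{|\tau-\Sigma|\le\e}|DF^*(\tau)|,\qquad
G(\Sigma)\le\max_{|\tau-DF(\bar\xi)|\le\e}G(\tau).
\end{equation}
\end{proposition}

\begin{proof}
Let $\chi\in C_c^\infty(B_{2R})$, with $0\le\chi\le1$ and $\chi=1$ on $B_R$. Let $\tilde f$ be the $8R\Z^2$-periodization of $\chi f-(\chi f)(\cdot-4Re_1)$. It has mean zero, equals $f$ on $B_R$, and satisfies $\|\tilde f\|_\infty\le\|f\|_\infty$.

For each $\bar\xi$, minimization on the torus gives a solution $U_{\bar\xi}$ with source $\tilde f$ such that $U_{\bar\xi}-\bar\xi\cdot x$ is periodic. It is smooth, and unique up to a constant. Apply \eqref{univ} with $c=\e/(8R)$ and $z=-8Rj$. The right-hand side equals $c\,\bar\xi\cdot z$, and we obtain
\begin{equation}\label{lattice}
G(\Sigma)\le G(\Sigma+\e j)\qquad\text{for all }j\in\Z^2 .
\end{equation}
The choices $j=\pm e_1,\pm e_2$ give the first inequality in \eqref{comp}. Choosing $j$ with $|\Sigma+\e j-DF(\bar\xi)|\le\e$ gives the second.

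It remains to select $\bar\xi$. By uniqueness and the $C^{1,\beta}$ estimates, the map $\bar\xi\mapsto DU_{\bar\xi}(x_0)$ is continuous. The function $G$ has its minimum at $DF(\bar\xi)$, and $\Lambda^{-1}I\le D^2G\le\lambda^{-1}I$. So \eqref{comp} shows that $|DU_{\bar\xi}-\bar\xi|$ is bounded independently of $\bar\xi$. By Brouwer's theorem the map is onto.
\end{proof}

\begin{corollary}\label{c:comp}
Let $F$ be convex and superlinear, and let $F_k\to F$ be regular. Let $U_k$ be given by Proposition \ref{p:comp} for $F_k$, with parameters $\e_k\le\e_0$. Suppose that $|DU_k|\le L$ at some point.
\begin{enumerate}
\item[(a)] Then $|DU_k|\le L'$ everywhere, where $L'$ depends only on $L$, $\e_0$ and the sequence $(F_k)$.
\item[(b)] Suppose that this holds for all $k$, and that $\e_k\to0$. Along a subsequence, $DU_k$ converges uniformly to a constant if $F$ is strictly convex, and $DF_k(DU_k)$ converges uniformly to a constant if $F\in C^1$.
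\end{enumerate}
\end{corollary}

\begin{proof}
We use Lemma \ref{l:conj} throughout. The first inequality in \eqref{comp}, at the given point, bounds $\bar\xi_k$. The second then bounds $G_k(\Sigma)$ from above for every value $\Sigma$ of $DF_k(DU_k)$. Since $F_k^*(\Sigma)\ge\rho|\Sigma|-\max_{\overline B_\rho}F_k$ for every $\rho$, this bounds $\Sigma$, and hence also $DF_k^*(\Sigma)$. This proves (a).

For (b), let $\bar\xi_k\to\bar\xi$. Let $(\xi,\Sigma)$ be any limit point of values of $(DU_k,DF_k(DU_k))$. Then $\Sigma\in\partial F(\xi)$. The minimum of $G_k$ is $-F_k(\bar\xi_k)$, so \eqref{comp} gives $F^*(\Sigma)-\bar\xi\cdot\Sigma\le-F(\bar\xi)$. That is, $\Sigma\in\partial F(\bar\xi)$. Hence $\xi=\bar\xi$ if $F$ is strictly convex, and $\Sigma=DF(\bar\xi)$ if $F\in C^1$.
\end{proof}

\section{Global Lipschitz regularity: proof of Theorem \ref{thm:dir}}\label{s:dir}

Fix regular integrands $F_k\to F$. Put $N=\|f\|_\infty$ and $R=\diam\Omega$, and assume $0\in\Omega$. Extend $f$ by zero, and let $f_k$ be its mollifications.

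\emph{Step 1. Approximation.} We smooth the domain and the datum together, following \cite{BB}. Let $\beta$ be the signed distance to $\partial\Omega$, negative in $\Omega$. It is convex. Set
\[
g^-=\sup_ya_y^-+\beta,\qquad g^+=\inf_ya_y^+-\beta .
\]
Then $g^-$ is convex, $g^+$ is concave, and both are $(K+1)$-Lipschitz and equal to $g$ on $\partial\Omega$. Moreover $\Omega=\{g^-<g^+\}$.

Let $g_k^\pm$ be their mollifications. For large $k$, the sets $\Omega_k=\{g_k^-<g_k^+\}$ are smooth convex subdomains of $\Omega$ that converge to $\Omega$. On $\partial\Omega_k$ the datum $g_k^-=g_k^+$ satisfies the bounded slope condition with constant $K+1$, by means of the tangent planes of $g_k^\pm$. Let $u_k\in C^\infty(\Omega_k)\cap C^1(\overline\Omega_k)$ solve \eqref{eq} for $F_k,f_k$ with this datum.

\emph{Step 2. The gradient at the boundary.} Let $y\in\partial\Omega_k$, with inner normal $n$, and let $a^+$ be the upper affine function at $y$, with slope $\xi^+$. For $0\le s\le R$ define $\mu(s)\ge0$ by
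\[
n\cdot DF_k\big(\xi^++\mu(s)n\big)=n\cdot DF_k(\xi^+)+N(R-s).
\]
The function $a^+(x)+\int_0^{(x-y)\cdot n}\mu(s)\,ds$ solves \eqref{eq} for $F_k$ with source $N$. It lies above $u_k$ on $\partial\Omega_k$, hence in $\Omega_k$, and it equals $u_k$ at $y$. Since $F_k\to F$ and $F$ is superlinear, $\mu(0)$ is bounded independently of $k$ and $y$. A lower barrier is built in the same way. Therefore
\[
|Du_k|\le L\quad\text{on }\partial\Omega_k,\qquad L=L(F,K,NR).
\]

\emph{Step 3. The gradient in the interior.} Let $L'$ be given by Corollary \ref{c:comp}(a), with $\e_0=4RN+1$. Suppose that $|Du_k(x_0)|>L'$ for some $x_0\in\Omega_k$. Let $U$ be the comparison solution for $F_k,f_k$ in $B_R$, with parameter $\e_0$ and $DU(x_0)=Du_k(x_0)$. By that corollary, $|DU|>L$ everywhere.

On $\partial\Omega_k$ the field $D(U-u_k)$ is thus homotopic to $DU$ through nonvanishing fields. Since $DU$ has no zero in $\overline\Omega_k$, the degree of $D(U-u_k)$ on $\Omega_k$ is zero. But this field vanishes at $x_0$, and all its zeros have negative index by Lemma \ref{l:plane}(a). This is a contradiction, so $|Du_k|\le L'$ in $\Omega_k$.

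\emph{Step 4. Conclusion.} By Lemma \ref{l:lim}, a subsequence converges to a Lipschitz solution $u$ with $u=g$ on $\partial\Omega$. Its stress $\sigma$ is bounded in terms of $F$ and $L'$. For $v\in u+W_0^{1,1}(\Omega)$,
\[
\mathcal F(v;\Omega)-\mathcal F(u;\Omega)=\int_\Omega\big(F(Dv)-F(Du)-\sigma\cdot(Dv-Du)\big)\,dx\ge0 .
\]
So $u$ is a minimizer, and any other minimizer $v$ satisfies $\sigma\in\partial F(Dv)$ a.e. Then $Dv\in\partial F^*(\sigma)$, which is bounded because $F^*$ is finite. \qed

\section{Homogeneous problems in a half-plane}\label{s:half}

A harmonic function in $\HH$ with boundary values $|x_2|$ cannot be Lipschitz. The same is true for every strictly convex integrand.

\begin{proposition}\label{p:corner}
Let $F$ be strictly convex, and let $u$ be Lipschitz in $\overline\HH$, with $u(0)=0$. Suppose that $u$ solves \eqref{eq} in $\HH$ with $f=0$. Then there are no $b\in\R$ and $\delta>0$ such that
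\[
u(0,t)\ge bt+\delta|t|\ \text{ for all }t\in\R,\qquad\text{or}\qquad u(0,t)\le bt-\delta|t|\ \text{ for all }t\in\R .
\]
\end{proposition}

\begin{proof}
By symmetry it suffices to exclude the first inequality. Subtracting a linear function from $u$ and translating $F$, we may assume $b=0$ and $\inf_\HH u/x_1=0$. Let $L$ be the Lipschitz constant of $u$, so that
\begin{equation}\label{lower}
u(x)\ge\max\{0,\ \delta|x_2|-Lx_1\}.
\end{equation}
We use polar coordinates $(r,\theta)$, with $|\theta|<\pi/2$ in $\HH$.

\emph{Step 1. A touching cone.} For $0<\e\le1$ choose $\tau\in\partial F(-\e e_1)$, and set
\[
u_\e=u+\e x_1,\qquad F_\e(\xi)=F(\xi-\e e_1)-F(-\e e_1)-\tau\cdot\xi\ge0 .
\]
Then $u_\e$ is a solution for $F_\e$, with a bounded stress $\sigma$. For $t>0$, the section $S_t=\{F_\e\le t\}$ is compact and strictly convex. Let $h_t$ be its support function. On the unit circle, $h_t$ is continuous and strictly increasing in $t$, and it tends uniformly to $0$ as $t\to0$.

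By \eqref{lower}, $u_\e/r$ has a positive lower bound. Hence
\[
t_*=\sup\{t>0:\ h_t\le u_\e\text{ in }\HH\}
\]
is positive. Since $\inf u/x_1=0$, we have $2\e e_1\notin S_t$ for $t<t_*$. Thus $t_*\le F_\e(2\e e_1)\le C\e$. By strict convexity and compactness, $F_\e$ has a positive lower bound on $\partial B_{\delta/2}$, independent of $\e$ and $\tau$. We fix $\e$ so small that $S_{t_*}\subset B_{\delta/2}$.

For $t_*/2\le t<t_*$ put $\Delta_t=u_\e-h_t$. These functions are uniformly Lipschitz. By the definition of $t_*$,
\begin{equation}\label{touch}
\inf_\HH\frac{\Delta_t}{r}>0,\qquad\lim_{t\uparrow t_*}\ \inf_\HH\frac{\Delta_t}{r}=0 .
\end{equation}
By \eqref{lower} there is $\theta_0\in(0,\pi/2)$, independent of $t$, such that
\begin{equation}\label{sides}
\Delta_t\ge\delta r/4\qquad\text{for }|\theta|\ge\theta_0 .
\end{equation}

\emph{Step 2. The cones are strict subsolutions.} For a unit vector $e$, the point $\xi_e=Dh_t(e)$ maximizes $\xi\cdot e$ on $S_t$. By \cite[Corollary 23.7.1]{R} there is $a(e)>0$ with $a(e)e\in\partial F_\e(\xi_e)$. We take the largest such number, which is a bounded Borel function of $e$. Since $a(e)\,e\cdot\xi_e\ge F_\e(\xi_e)=t$, we have $a\ge a_0:=t_*/\delta$.

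Let $Y=a(x/r)\,x/r-\sigma$. Then $|Y|\le C_0$ with $C_0$ independent of $t$, and $\diver Y=a/r$ in distributions. By monotonicity of $\partial F_\e$, we also have $Y\cdot D\Delta_t\le0$ a.e. Every Lipschitz $\psi\ge0$ with compact support in $\HH$ satisfies
\begin{equation}\label{strict}
a_0\int\frac{\psi}{r}\,dx\le-\int Y\cdot D\psi\,dx .
\end{equation}

\emph{Step 3. An integral bound.} For $\psi=\chi/\Delta_t$, with $\chi\ge0$, inequality \eqref{strict} gives
\[
a_0\int\frac{\chi}{r\Delta_t}\,dx\le C_0\int\frac{|D\chi|}{\Delta_t}\,dx .
\]
Fix a smooth $\zeta(\theta)\ge0$ with compact support in $(-\pi/2,\pi/2)$ and equal to $1$ for $|\theta|\le\theta_0$. For $\rho>0$ let $\gamma(r)=\min\{r/\rho,\rho/r\}^\kappa$, where $\kappa=a_0/(2C_0)$. Take $\chi=\zeta\,(\gamma-s)_+$ and let $s\downarrow0$. All integrals are finite by \eqref{touch}, and we get
\[
a_0\int\frac{\zeta\gamma}{r\Delta_t}\,dx\le C_0\kappa\int\frac{\zeta\gamma}{r\Delta_t}\,dx+C_0\int\frac{|\zeta'|\gamma}{r\Delta_t}\,dx .
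\]
The first term on the right is absorbed on the left. The second is bounded by \eqref{sides}, since $\int_0^\infty\gamma\,dr/r=2/\kappa$. Therefore
\begin{equation}\label{harn}
\int_{\rho/2}^{2\rho}\int_{-\theta_0}^{\theta_0}\frac{d\theta\,dr}{\Delta_t}\le C_1,
\end{equation}
with $C_1$ independent of $\rho$ and $t$.

\emph{Step 4. Conclusion.} Let $0<s<\delta/8$. By \eqref{touch} there are $t$ and $p\in\HH$ with $\Delta_t(p)<s\rho$, where $\rho=|p|$. Let $O$ be the component containing $p$ of
\[
\{x\in\HH:\ \rho/2<r<2\rho,\ \Delta_t<s\rho\}.
\]
By \eqref{sides}, $O\subset\{|\theta|<\theta_0\}$. If $\overline O$ met neither of the circles $r=\rho/2$ and $r=2\rho$, then $\psi=(s\rho-\Delta_t)\mathbf 1_O$ would be admissible in \eqref{strict}. This is impossible, because the right-hand side would be $\int_OY\cdot D\Delta_t\le0$.

So $O$ meets every circle with radius in $(\rho/2,\rho)$, or every circle with radius in $(\rho,2\rho)$. On each of them there is an angle $\theta_r\in(-\theta_0,\theta_0)$ with $\Delta_t\le s\rho+C\rho|\theta-\theta_r|$. Hence the left-hand side of \eqref{harn} is at least $(2C)^{-1}\log(1+C\theta_0/s)$. Letting $s\to0$ gives a contradiction.
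\end{proof}

\section{Local regularity: proof of Theorem \ref{thm:loc}}\label{s:loc}

We first prove an estimate for smooth solutions. Cases (i) and (ii) refer to the two hypotheses of Theorem \ref{thm:loc}.

\begin{proposition}\label{p:apriori}
Let $F$ be convex and superlinear and satisfy (i) or (ii). Let $F_k\to F$ be regular. Given $L,N,\delta>0$, there is $\rho\in(0,1)$ with the following property. If $k\ge1/\rho$ and $u\in C^\infty(B_1)$ satisfies
\[
|Du|\le L,\qquad|\diver DF_k(Du)|\le N,
\]
then the oscillation over $B_\rho$ of $Du$ in case (i), and of $DF_k(Du)$ in case (ii), is at most $\delta$.
\end{proposition}

\begin{proof}
\emph{Step 1. Blow-ups.} Suppose not. After relabeling, there are such functions $u_k$, with $u_k(0)=0$ and $\sigma_k=DF_k(Du_k)$, for which the oscillation exceeds $\delta$ on discs $B_{\rho_k}$ with $\rho_k\to0$. Set
\[
q_k=\partial_2u_k\ \text{ in case (i)},\qquad q_k=\sigma_k\cdot e_1\ \text{ in case (ii)}.
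\]
Passing to a subsequence and rotating the axes, we may assume $\osc_{B_{\rho_k}}q_k\ge\delta/2$. We may also assume that $u_k\to u_\infty$ uniformly, that $\sigma_k\to\sigma_\infty$ weakly$^*$, and that $\sup_{B_r}q_k$ and $\inf_{B_r}q_k$ converge for each rational $r\in(0,1)$. Then
\[
M:=\lim_{r\to0}\lim_{k\to\infty}\sup_{B_r}q_k\ >\ m:=\lim_{r\to0}\lim_{k\to\infty}\inf_{B_r}q_k .
\]

A \emph{blow-up} is a pair $(u,v)$ of Lipschitz functions on $\R^2$, vanishing at $0$, such that for some $r_j\to0$
\[
u_\infty(r_jx)/r_j\to u\ \text{ locally uniformly},\qquad\sigma_\infty(r_jx)\to-JDv\ \text{ weakly}^*.
\]
By Lemma \ref{l:lim}, blow-ups exist and are homogeneous pairs. By a diagonal argument, every sequence of dilates $(u,v)(\lambda_ix)/\lambda_i$ of a blow-up, with $\lambda_i>0$, has a subsequence converging locally uniformly to a blow-up.

Put $\varphi=u$ in case (i) and $\varphi=v$ in case (ii). Then
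\begin{equation}\label{range}
m\le\partial_2\varphi\le M\quad\text{a.e.}
\end{equation}
By the remarks after \eqref{pair}, Proposition \ref{p:corner} applies in both cases to this component of any homogeneous pair. In Steps 2--4 we prove that every blow-up satisfies
\begin{equation}\label{claim}
\sup_{t\ne0}\frac{\varphi(te_2)}{t}=M,\qquad\inf_{t\ne0}\frac{\varphi(te_2)}{t}=m .
\end{equation}
The two identities are symmetric. So we suppose, for a contradiction, that $\varphi(te_2)/t\le M-\eta$ for some $\eta>0$ and all $t\ne0$.

\emph{Step 2. Comparison.} Let $\tilde u_j(x)=u_{k_j}(r_jx)/r_j$. If $k_j\to\infty$ fast enough, then $\tilde u_j\to u$, the stresses of $\tilde u_j$ converge weakly$^*$ to $-JDv$, and there are points $x_j\to0$ with $q_{k_j}(r_jx_j)\to M$.

The source of $\tilde u_j$ is bounded by $Nr_j$. Apply Proposition \ref{p:comp} with $R_j=r_j^{-1/2}$ and $\e_j=4Nr_j^{1/2}$. This gives solutions $U_j$ of the same equation as $\tilde u_j$ in $B_{R_j}$, with $DU_j(x_j)=D\tilde u_j(x_j)$. We normalize $U_j(x_j)=\tilde u_j(x_j)$.

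By Corollary \ref{c:comp} and Lemma \ref{l:lim}, along a subsequence, $U_j$ and its stress converge to $U$ and $-JDV$. Here $(U,V)$ is a homogeneous pair on $\R^2$ vanishing at $0$. Let $\Phi=U$ in case (i) and $\Phi=V$ in case (ii). By Corollary \ref{c:comp}(b) and the choice of $x_j$, the function $\Phi$ is linear and $\partial_2\Phi=M$.

Let $W=(U-u,V-v)$. Denote by $w=\Phi-\varphi$ one of its components and by $w^*$ the other. By \eqref{range} and our assumption,
\[
\partial_2w\ge0,\qquad w(te_2)/t\ge\eta\quad(t\ne0).
\]
As $w$ is Lipschitz, there is $C$ such that $w>0$ for $x_2>C|x_1|$ and $w<0$ for $x_2<-C|x_1|$.

The pair $(w,w^*)$ is a locally uniform limit of the pairs $(w_j,w_j^*)$ that Lemma \ref{l:plane} associates with $U_j-\tilde u_j$. In case (ii) they are taken in the reverse order. These pairs vanish at $x_j$ together with their gradients. They are not constant for large $j$, because $w\not\equiv0$.

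\emph{Step 3. Separation.} Let $Z=\{W=0\}$. We claim that for one of the half-planes $H=\pm\HH$, no component of $H\setminus Z$ meets both $\{w>0\}$ and $\{w<0\}$.

Otherwise, each half-plane contains a path from $\{w>0\}$ to $\{w<0\}$ that avoids $Z$. Prolong each path vertically, upwards from its positive end and downwards from its negative end. Then close up with two horizontal segments at heights $\pm T$, with $T$ large. We obtain a closed curve $\mathcal C$, disjoint from $Z$, that winds once around $0$.

Any two points of $\mathcal C\cap\{w>0\}$ can be joined in $\{w>0\}$ by two vertical segments and a horizontal one. Fix a disc $B$ that contains $\mathcal C$ and all these segments.

For large $j$, Lemma \ref{l:plane}(b) gives two paths from $x_j$ to $\partial B$. Each of them meets $\mathcal C$. So there are $p_j^1,p_j^2\in\mathcal C$ with $w_j^*(p_j^i)=0$, lying in different components of $\overline B\cap\{w_j>0\}$. Along a subsequence $p_j^i\to p^i\in\mathcal C$, with $w^*(p^i)=0$ and $w(p^i)\ge0$. Since $p^i\notin Z$, we have $w(p^i)>0$.

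Thus $p^1$ and $p^2$ are joined by a path in $B\cap\{w>0\}$. For large $j$, $w_j$ is positive on a fixed neighborhood of this path. Then $p_j^1$ and $p_j^2$ lie in the same component, a contradiction. The claim follows.

\emph{Step 4. Gluing.} Let $O$ be the union of the components of $H\setminus Z$ that meet $\{w>0\}$. Since $W=0$ on $H\cap\partial O$, the pair
\[
(\hat u,\hat v)=(U,V)-W\mathbf 1_O
\]
is Lipschitz in $H$. Its gradient agrees a.e.\ with that of $(u,v)$ in $O$, and with that of $(U,V)$ in $H\setminus O$. So it is a homogeneous pair.

By Step 3, $w\mathbf 1_O=w_+$ in $H$. The component of $(\hat u,\hat v)$ that corresponds to $\varphi$ is therefore $\Phi-w_+$. On the vertical axis,
\[
(\Phi-w_+)(te_2)\le Mt-\eta\,t_+=\Big(M-\frac\eta2\Big)t-\frac\eta2\,|t| .
\]
This contradicts Proposition \ref{p:corner}, after a reflection if $H=-\HH$. Hence \eqref{claim} holds.

\emph{Step 5. Conclusion.} Take any blow-up. By \eqref{claim} there are numbers $t_i$, all of the same sign $s\in\{1,-1\}$, with $\varphi(t_ie_2)/t_i\to M$. Dilating by $|t_i|$ and passing to the limit gives a blow-up with $\varphi(se_2)=sM$. By \eqref{range}, $\varphi(te_2)=Mt$ for $t$ between $0$ and $s$. Dilating by factors that tend to $0$ gives a blow-up with
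\[
\varphi(te_2)=Mt\qquad\text{whenever }st>0 .
\]
This property is preserved by further dilations and limits.

For this blow-up, the infimum in \eqref{claim} can only be approached on the opposite ray, because $m<M$. Repeating the two dilations, we reach a blow-up that also satisfies $\varphi(te_2)=mt$ whenever $st<0$. Its restriction to $\HH$ has a corner in its boundary values. This contradicts Proposition \ref{p:corner}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:loc}]
After scaling and subtracting a constant, we may assume $\Omega=B_1$, $u(0)=0$, $|Du|\le L$ and $|f|\le N$.

We first modify $F$ at infinity. Let $Q(\xi)=\kappa(|\xi|^2-(L+2)^2)$. Choose $\kappa$ so large that $Q<F-1$ for $|\xi|\le L+1$, and $Q>F+1$ for $|\xi|=L+3$. Let $\operatorname{Max}$ be a mollification of $(s,t)\mapsto\max\{s,t\}$ that agrees with it for $|s-t|\ge1$. Define $\tilde F=\operatorname{Max}(F,Q)$ in $B_{L+3}$, and $\tilde F=Q$ outside.

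Then $\tilde F$ is convex, equals $F$ on $B_{L+1}$, and inherits (i) or (ii). By convexity, $u$ minimizes the corresponding functional $\tilde{\mathcal F}$ under smooth compactly supported variations. By density, it minimizes $\tilde{\mathcal F}$ in $u+W_0^{1,2}(B_1)$.

Let $F_k$ be the mollification of $\tilde F$ at scale $1/k$, plus $|\xi|^2/k$. These integrands are regular, and $F_k\ge\tilde F$. Let $f_k$ be the mollifications of $f\mathbf 1_{B_1}$, and let $u_k\in u+W_0^{1,2}(B_1)$ solve \eqref{eq} for $F_k,f_k$. The $u_k$ are bounded in $W^{1,2}$. By lower semicontinuity, a subsequence converges weakly to a minimizer $\tilde u$ of $\tilde{\mathcal F}$.

In case (i), $\tilde u=u$. In case (ii), $\tilde F$ is affine on the segment $[Du(x),D\tilde u(x)]$ for a.e.\ $x$, and so $D\tilde F(D\tilde u)=DF(Du)$.

Next we bound $Du_k$. For $|\xi|\ge L+4$ we have $D^2F_k(\xi)=2(\kappa+1/k)I$. Let $w=\partial_eu_k$ with $|e|=1$. Test the differentiated equation with $(w-s)_+\chi^2$, where $s\ge L+4$ and $0\le\chi\le1$ is a cut-off function. We find
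\[
\int_{\{w>s\}}|Dw|^2\chi^2\le C\int(w-s)_+^2|D\chi|^2+CN^2\,\big|\{w>s\}\cap\operatorname{spt}\chi\big| .
\]
By De Giorgi's theorem \cite[Theorem 7.2]{Gi}, $|Du_k|\le L_1$ in $B_{3/4}$, with $L_1=L_1(F,L,N)$.

Now apply Proposition \ref{p:apriori} to $\tilde F$, on the discs of radius $1/4$ centered in $B_{1/2}$. The oscillation bounds pass to the weak$^*$ limits of $Du_k$ in case (i), and of $DF_k(Du_k)$ in case (ii). By Lemma \ref{l:lim}, these limits are $Du$ and $DF(Du)$, respectively.
\end{proof}

\section{Unbounded sources: proof of Theorem \ref{thm:ex}}\label{s:ex}

We move the gradient along a path of infinite length, on a nested sequence of discs. Each move costs an arbitrarily small amount in $L^d$.

\emph{Step 1. A polyhedral integrand.} Let $S=[-1,1]\times\{0\}$. Join the segments $[-1,1]\times\{2^{-j}\}$, $j\ge0$, by vertical segments placed alternately at their right and left ends. Subdivide the resulting zigzag by consecutive points $a_0,a_1,\dots$ that include all its corners. We require the pieces lying in $\{\xi_2\le2^{-j}\}$ to have length at most $2^{-j-2}$.

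Let $\mathcal A=\{a_i\}\cup S$. The closed disc with diameter $[a_i,a_{i+1}]$ contains no other point of $\mathcal A$. Define
\[
P(\xi)=\max_{a\in\mathcal A}\big(a\cdot\xi-\tfrac12|a|^2\big)=\tfrac12|\xi|^2-\tfrac12\operatorname{dist}(\xi,\mathcal A)^2 .
\]
Then $P$ is convex and equals $|\xi|^2/2$ on $S$. In a neighborhood $\mathcal N_i$ of $[a_i,a_{i+1}]$, which we take within distance $2^{-i}$ of this segment, only $a_i$ and $a_{i+1}$ compete in the maximum.

\emph{Step 2. One move.} Suppose that $Du=\sigma=a_i$ in a disc $D_i$. We modify $u$ and $\sigma$ on a compact subset of $D_i$ so that $u$ stays smooth and, in $D_i$,
\begin{equation}\label{move}
Du\in\mathcal N_i,\qquad\sigma\in\partial P(Du),\qquad\|\diver\sigma\|_{L^{i+1}}\le2^{-i}.
\end{equation}
In addition, we will have $Du=\sigma=a_{i+1}$ in a smaller disc $D_{i+1}\Subset D_i$.

Rotate the axes so that $a_{i+1}-a_i=2be_1$ with $b>0$, and let $\xi_*=a_i+be_1$. In $\mathcal N_i$, the set $\partial P(\xi)$ contains $a_i$ if $(\xi-\xi_*)\cdot e_1\le0$. It contains $a_{i+1}$ if $(\xi-\xi_*)\cdot e_1\ge0$. It contains the whole segment $[a_i,a_{i+1}]$ if equality holds.

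Fix $\chi\in C_c^\infty(-1,1)$ with $0\le\chi\le1$ and $\chi=1$ near $0$. We add to $u$, one after another, three functions of the form
\[
\ell\,p(x_1/\ell)\,\chi(x_2/h),\qquad p\in C_c^\infty(-1,1).
\]
Here the origin is the center of $D_i$. Each function is supported in the region where the previous one has produced its new constant gradient.

For the first, take $-\e\le p'\le b$, with $p'=b$ near $0$. If $\e$ and $\ell/h$ are small, the gradient stays in $\mathcal N_i\cap\{(\xi-\xi_*)\cdot e_1\le0\}$, and it equals $\xi_*$ near the origin. We keep $\sigma=a_i$.

For the second, take $p=sp_0$ with $s>0$. We choose $p_0$ with $p_0'=1$ near $0$, with $\{p_0'>0\}\subset(-\frac14,\frac14)$, and with $\{p_0'<0\}\subset(\frac12,1)$. Let $\rho\in C_c^\infty(-\frac12,\frac12)$, with $0\le\rho\le1$ and $\rho=1$ on $[-\frac14,\frac14]$. Set
\[
\sigma=a_i+2b\,\rho(x_1/\ell)\,\mathbf 1_{\{|x_2|<h\}}\,e_1 .
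\]
For every $d<\infty$ we have $\|\diver\sigma\|_{L^d}\le Cb\,\ell^{-1}(\ell h)^{1/d}$. We take $h$ so small that the bound in \eqref{move} holds, and then $s$ so small that $Du\in\mathcal N_i$ and $s<b$. The quantity $(Du-\xi_*)\cdot e_1$ is zero or has the sign of $p_0'$. Hence $\sigma\in\partial P(Du)$. Near the origin, $Du=\xi_*+se_1$ and $\sigma=a_{i+1}$.

For the third, take $-\e\le p'\le b-s$, with $p'=b-s$ near $0$, and with $\e\le s$ and $\ell/h$ small. We keep $\sigma=a_{i+1}$. This completes the move.

\emph{Step 3. Iteration.} Start from $u=a_0\cdot x$ and $\sigma=a_0$ in $D_0=B_1$. Perform all the moves, with the discs $D_i$ shrinking to a point $x_*$. The limit $u$ is Lipschitz, smooth away from $x_*$, and affine near $\partial B_1$. The limit $\sigma$ is bounded, lies in $\partial P(Du)$ a.e., and has $\diver\sigma\in L^d$ for every $d<\infty$. Each value $a_i$ is taken by $Du$ on an open subset of $D_i$. So $Du$ has no limit at $x_*$.

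\emph{Step 4. Strict convexity.} For $j\ge1$ let
\[
\omega_j(\xi)=\Big(\frac{\xi_1^2}{(1+1/j)^2}+j^2\xi_2^2-1\Big)_+^3 .
\]
This function is convex and $C^2$. It vanishes on an ellipse $E_j$ that contains $S$ in its interior, and it is strictly convex outside $E_j$. Moreover $\bigcap_jE_j=S$.

Since $\mathcal N_i\subset E_j$ for large $i$, the field $D\omega_j(Du)$ vanishes near $x_*$. Its divergence is therefore bounded. Choose $\e_j>0$ so small that $\omega=\sum_j\e_j\omega_j$ converges in $C^2_{loc}$ and $\sum_j\e_j\|\diver D\omega_j(Du)\|_\infty<\infty$.

The integrand $F=P+\omega$ is superlinear. If $F$ were affine on a segment, so would be $P$ and each $\omega_j$. The segment would then lie in $S$, where $P$ is strictly convex. Hence $F$ is strictly convex. Finally, $u$ solves \eqref{eq} with stress $\sigma+D\omega(Du)$, whose divergence lies in $L^d$ for all $d<\infty$. \qed

\end{document}
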